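\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\mathrm{Ad}\,}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\ot}{\otimes}
\newcommand{\stat}[2]{\medskip\noindent{\bf #1} {\sl #2}\smallskip}
\newcommand{\pf}{\noindent{\bf Proof.} }
\numberwithin{equation}{section}

\begin{document}

\title{Haar Weights and Algebraic Duality\\ for Locally Compact Quantum Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The duality theorem of Doplicher, Pinzari and Roberts recovers a multiplicative unitary from a tensor $C^*$--category generated by an ambidextrous Hilbert space. We determine exactly when it recovers a locally compact quantum group. Two families of operators formed from the arrows must contain enough self-adjoint elements; equivalently, the two antipodes must be closable. The Haar weights are constructed from this condition alone. In particular, every modular multiplicative unitary, and hence every manageable one, has Haar weights. The same criterion applies to $C^*$--algebras with an endomorphism.
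\end{abstract}

\section{Introduction}

A duality theorem for quantum groups should decide, from the arrows of a tensor $C^*$--category, whether that category comes from a quantum group. In the non-compact case, Doplicher, Pinzari and Roberts \cite[Thm.~6.13]{DPR} proved that a tensor $C^*$--category generated by an ambidextrous Hilbert space is the minimal representation category of a multiplicative unitary in the sense of Baaj and Skandalis \cite{BS}. Pinzari and Roberts \cite{PR} went on to embed tensor $W^*$--categories with a regular object in such representation categories, and Meyer and Roy \cite{MR} showed that the outcome does not depend on the regular object chosen. What is reconstructed in each case is a solution of the pentagon equation. Every locally compact quantum group in the sense of Kustermans and Vaes \cite{KV1,KV2} provides such a solution, but the converse is false, and these theorems do not say which categories come from locally compact quantum groups.

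The difficulty is the existence of Haar weights. Woronowicz \cite{W1} obtained the antipode and its polar decomposition for manageable multiplicative unitaries, and So\l tan and Woronowicz \cite{SW} extended this to modular ones. In \cite{W2}, Woronowicz wrote down an invariant weight, which is a Haar weight whenever it is semifinite. As far as we know, it has remained open whether a manageable multiplicative unitary always has Haar weights. They have been constructed for one class of examples at a time; see \cite{DJM} for a recent instance.

Our duality result, Thm.~5.2, closes this gap. A category as in \cite[Thm.~6.13]{DPR} is the minimal representation category of a locally compact quantum group if and only if its Hilbert space is {\it closable}. This condition asks that certain sums of products of arrows give enough self-adjoint operators. It mentions no weight, conjugation or unbounded operator, and regularity is not assumed. The quantum group is unique, and every locally compact quantum group occurs. Thm.~5.3 sharpens the $C^*$--algebraic duality theorem \cite[Thm.~6.12]{DPR} in the same way.

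Both results rest on Thm.~4.3: {\it a multiplicative unitary comes from a locally compact quantum group if and only if its two antipodes are closable}. It follows that all modular multiplicative unitaries have Haar weights (Cor.~4.4). We do not decide whether every regular multiplicative unitary is closable.

Section 2 derives the polar decomposition of the antipodes from their closability. The method is familiar from \cite{KV1}; related systems of axioms without Haar weights are discussed in \cite{MV,VD}.

In Section 3, a weighted trace of the kind used in \cite{W2} is made to yield two commuting operator valued weights, one for left and one for right translations.

In Section 4, these define two Radon--Nikodym cocycles for an arbitrary weight, and comparing the two shows that they are coboundaries. This follows the pattern of Mackey's construction of Haar measure from a quasi-invariant measure \cite{M}. When Haar weights are already given, such cocycles are due to Yamanouchi \cite{Y}; see also \cite[Appendix]{BV}.

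Section 5 contains the duality theorems. An appendix shows that closability does not follow from the hypotheses of \cite[Thm.~6.13]{DPR}.

Scalar products are linear in the second variable. We write $\omega_{\xi,\eta}=(\xi,\cdot\,\eta)$, $\omega_\xi=\omega_{\xi,\xi}$ and $\bar\omega(x)=\overline{\omega(x^*)}$. The flip is $\vartheta$, transposition is $\top:B(L)\to B(\bar L)$, and ``nsf'' stands for normal, semifinite and faithful. Tensor products of algebras are von Neumann tensor products. Let $V$ be a multiplicative unitary on $K\ot K$, so that $V_{12}V_{13}V_{23}=V_{23}V_{12}$. For $\omega\in B(K)_*$ and $x\in B(K)$ put
$$\lambda(\omega)=(\omega\ot\id)V,\qquad \hat\lambda(\omega)=(\id\ot\omega)V,$$
$$\Delta(x)=V(x\ot1)V^*,\qquad \hat\Delta(x)=V^*(1\ot x)V.$$
Then $(\id\ot\Delta)V=V_{12}V_{13}$ and $(\hat\Delta\ot\id)V=V_{13}V_{23}$. The ranges of $\lambda$ and $\hat\lambda$ are non-degenerate algebras \cite{BS}, whose $\sigma$--weak closures we call $M$ and $\hat M$. A representation of $V$ is a unitary $U$ on $L\ot K$ with $U_{12}U_{13}V_{23}=V_{23}U_{12}$. With $U\times U':=U_{13}U'_{23}$, the representations form a tensor $W^*$--category ${\cal R}(V)$.

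A locally compact quantum group $\G$ is a von Neumann algebra with a normal unital coassociative coproduct and with left and right invariant nsf weights \cite{KV2}. Right invariance of $\varphi$ means that $\varphi((\id\ot\omega)\Delta(x))=\omega(1)\varphi(x)$ for normal $\omega\geq0$ and for $x\geq0$ of finite weight. We say that $V$ is {\it a multiplicative unitary of} $\G$ if $M$ is a von Neumann algebra and $(M,\Delta)$ is the locally compact quantum group $\G$.

\section{Closable Multiplicative Unitaries}

Formally, the antipodes of $V$ are the maps $\lambda(\mu)\mapsto\lambda(\bar\mu)^*$ and $\hat\lambda(\mu)\mapsto\hat\lambda(\bar\mu)^*$. An antipode is {\it closable} if the $\sigma$--weak closure of its graph contains no pair $(0,b)$ with $b\neq0$. We call $V$ {\it closable} if both antipodes are. This has a reformulation free of limits.

\stat{2.1 Lemma}{The first antipode is closable if and only if the functionals $\omega\in B(K)_*$ with $\hat\lambda(\omega)$ self-adjoint separate the points of $B(K)$. The same holds for the second antipode, with $\lambda$ in place of $\hat\lambda$.}

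\pf A pair $(\omega',\bar\omega)$ annihilates the graph of the first antipode if and only if $\hat\lambda(\omega')+\hat\lambda(\omega)^*=0$. In that case $\hat\lambda(\omega-\omega')$ and $\hat\lambda(i\omega+i\omega')$ are self-adjoint. So the $\omega$ that occur form the linear span of the functionals in the statement. Now apply the Hahn--Banach theorem. The second antipode is treated in the same way.\smallskip

Up to Theorem 4.3, $V$ is assumed to be closable. By the lemma, the ranges of $\lambda$ and $\hat\lambda$ have norm dense subspaces spanned by self-adjoint elements. Hence $M$ and $\hat M$ are von Neumann algebras, $V\in\hat M\ot M$, and $\Delta$ and $\hat\Delta$ restrict to coproducts on them.

\stat{2.2 Proposition}{There are involutive $^*$--antiautomorphisms $R$, $\hat R$ and continuous one-parameter automorphism groups $\tau$, $\hat\tau$ of $M$, $\hat M$ such that
\begin{description}
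\item{\rm a)} $(\hat R\ot R)V=V=(\hat\tau_t\ot\tau_t)V$;
\item{\rm b)} $\Delta\tau_t=(\tau_t\ot\tau_t)\Delta$, \ $\Delta R=(R\ot R)\Delta^{\rm op}$, \ $\hat\Delta\hat R=(\hat R\ot\hat R)\hat\Delta^{\rm op}$;
\item{\rm c)} $\lambda(\mu)\in D(\tau_{-i/2})$ and $\tau_{-i/2}(\lambda(\mu))=R(\lambda(\bar\mu)^*)$.
\end{description}}

\pf Since $\lambda(\mu)\lambda(\mu')=\lambda((\mu\ot\mu')\hat\Delta)$, the set ${\cal A}=\{\lambda(\mu):\mu=\bar\mu\}$ is a real algebra. A functional $\omega$ is real on ${\cal A}$ if and only if $\hat\lambda(\omega)$ is self-adjoint.

Take such an $\omega$. By polar decomposition, $\omega=(\eta,\pi_\omega(\cdot)\xi)$ on $M$, where $\pi_\omega$ is a normal representation for which both $\xi$ and $\eta$ are cyclic. Let $E_\omega$ be the closure of $\pi_\omega({\cal A})\xi$. Then $E_\omega+iE_\omega$ is dense. The closed complex subspace $E_\omega\cap iE_\omega$ is invariant under ${\cal A}$, hence under $M$. It is orthogonal to $\eta$, because $(\eta,\cdot)$ is real on it. It is therefore zero.

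Take the direct sum over all such $\omega$. We obtain a normal representation $\pi$ on a space $H$, faithful by Lemma 2.1, and a closed real subspace $E$ invariant under $\pi({\cal A})$, with $E+iE$ dense and $E\cap iE=0$. Let $G$ be the closed antilinear involution with fixed space $E$. Then
\begin{equation}\label{G}
G\,\pi(\lambda(\mu))\supset\pi(\lambda(\bar\mu))\,G .
\end{equation}
The fixed space of $G^*$ is $E'=\{\eta:(\eta,E)\subset{\mathbb R}\}$. Write $G=IQ^{1/2}$ for the polar decomposition, so that $I^2=1$ and $IQI=Q^{-1}$. Construct $\hat\pi,\hat E,\hat G,\hat I,\hat Q$ in the same way from $\hat\lambda$, and put $U=(\hat\pi\ot\pi)V$.

Let $\xi\in E$, $\eta\in E'$, $\hat\xi\in\hat E$ and $\hat\eta\in\hat E'$. As $\omega_{\eta,\xi}\pi$ is real on ${\cal A}$, the operator $(\id\ot\omega_{\eta,\xi})U$ is self-adjoint. Likewise $(\omega_{\hat\eta,\hat\xi}\ot\id)U$ is self-adjoint. Hence
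$$(\hat\xi\ot\eta,U\hat\eta\ot\xi)=\overline{(\hat\eta\ot\eta,U\hat\xi\ot\xi)}=(\hat\eta\ot\xi,U\hat\xi\ot\eta).$$
The fixed space $E_0$ of $T=\hat G^*\ot G$ is the closed real span of the vectors $\hat\eta\ot\xi$, and $E_0'$ is the closed real span of the vectors $\hat\xi\ot\eta$. So $(f',Uf)=\overline{(f',U^*f)}$ for $f\in E_0$ and $f'\in E_0'$. Thus $U+U^*$ and $i(U-U^*)$ leave $E_0$ invariant. This gives $TU\supset U^*T$ and $TU^*\supset UT$, that is, $T=UTU$.

By uniqueness of the polar decomposition, $U$ commutes with $\hat Q^{-1}\ot Q$ and $U=(\hat I\ot I)U^*(\hat I\ot I)$. Slicing shows that we may define $\tau$ and $R$ by
\begin{equation}\label{cov}
\pi(\tau_t(x))=Q^{it}\pi(x)Q^{-it},\qquad \pi(R(x))=I\pi(x)^*I,
\end{equation}
and $\hat\tau$ and $\hat R$ likewise from $\hat Q^{-1}$ and $\hat I$. This proves a). We get b) by applying a) to $(\id\ot\Delta)V=V_{12}V_{13}$ and $(\hat\Delta\ot\id)V=V_{13}V_{23}$. Finally, c) is (\ref{G}) rewritten.\smallskip

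A {\it covariant triple} $(\pi,Q,I)$ on $H\neq0$ consists of a unital normal representation of $M$, a non-singular positive self-adjoint operator and an antiunitary involution, satisfying $IQI=Q^{-1}$ and (\ref{cov}). We have just found one with $\pi$ faithful. Direct sums of covariant triples are covariant, and so is $((\pi\ot\pi)\Delta,\,Q\ot Q,\,\vartheta(I\ot I))$, by b). For any covariant triple we write
$$G=IQ^{1/2},\qquad F=G^*=IQ^{-1/2},\qquad X=(\id\ot\pi)V.$$
By c), (\ref{G}) holds again. Taking $\mu=\omega_{\beta,\gamma}$ there, we find
\begin{equation}\label{man}
(\gamma\ot\xi,X(\beta\ot G\eta))=(\gamma\ot\eta,X^*(\beta\ot F\xi))
\end{equation}
for $\beta,\gamma\in K$, $\xi\in D(F)$ and $\eta\in D(G)$.

We next need two forms of ergodicity. For modular unitaries, part a) below is in \cite{MRW}. Part b) is a matrix version, without Haar weights, of \cite[Lemma 6.4]{KV1}.

\stat{2.3 Lemma}{{\rm a)} If $x,y\in B(K)$ and $V(x\ot1)V^*=1\ot y$, then $x$ is a scalar. So is any $x\in M$ with $\Delta(x)=x\ot1$.

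{\rm b)} If $p\in\hat M\ot B(L)$ is a projection and $V_{12}p_{13}V_{12}^*\leq p_{23}$, then $p\in1\ot B(L)$.}

\pf a) The equation forces $x\in\hat M$ and $y\in M$, and it also holds for the pair $\hat\tau_t(x),\tau_t(y)$. Averaging with Gaussians, we may assume that $y$ is entire for $\tau$. Then $\pi(y)^*$ leaves $D(F)$ invariant. As $X(x\ot1)=(1\ot\pi(y))X$, equation (\ref{man}) gives $x\beta\ot F\xi=\beta\ot F\pi(y)^*\xi$. So every $\beta$ is an eigenvector of $x$, and $x$ is a scalar. The second assertion follows by applying $R$.

b) The hypothesis reads $p_{13}\leq(\hat\Delta\ot\id)p$. Put $p'=(\hat R\ot\top)p$. By Proposition 2.2b),
$$p'_{23}\leq(\hat\Delta\ot\id)p'=V_{12}^*p'_{23}V_{12}.$$
So $V_{12}$ maps the range of $p'_{23}$ into itself, and the range of $p'$ is invariant under $M\ot1$. Since $M$ is self-adjoint, $p'$ commutes with $M\ot1$, and the inequality is an equality. Hence $V_{12}p_{13}V_{12}^*=p_{23}$. By a), all slices $(\id\ot\omega)p$ are scalars.

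\section{Operator Valued Weights}

Fix a covariant triple and let $\chi=\Tr(Q^{-1}\cdot)$. This weight on $B(H)$ is a sum of vector functionals, and $\chi(\xi\xi^*)=\|F\xi\|^2$, read as $\infty$ for $\xi\notin D(F)$.

The map $\id\ot\chi$ takes values in the extended positive part \cite{H}, whose elements are lower semicontinuous quadratic forms with values in $[0,\infty]$. The unbounded maps in this section are sums of normal completely positive maps. They can therefore be composed and tensored with identity maps, and they commute when they act on different legs. An unbounded form on a tensor product is not determined by its values on elementary tensors, so we carry along an auxiliary Hilbert space $L$.

\stat{3.1 Proposition}{For every positive $Y\in B(L\ot H)$ we have, on $L\ot K$,
$$(\id\ot\id\ot\chi)(X_{23}^*Y_{13}X_{23})=(\id\ot\chi)(Y)\ot1.$$}

\pf Every positive operator is a sum of positive operators of rank one, so we may take $Y=\Xi\,\Xi^*$ with $\Xi\in L\ot H$. Call the left hand side $q$. For $\beta\in L\ot K$ define $c_\beta:H\to K$ by
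$$(\gamma,c_\beta\eta)=(\Xi_{13}\gamma_2,X_{23}(\beta\ot\eta)).$$
Then $q(\beta)=\chi(c_\beta^*c_\beta)=\sum_j\|Fc_\beta^*e_j\|^2$ for an orthonormal basis $(e_j)$ of $K$. So $q(\beta)$ is finite exactly when there is a vector $T\beta\in K\ot H$ with
\begin{equation}\label{T}
(\gamma\ot\eta,T\beta)=(\gamma,c_\beta G\eta),\qquad\gamma\in K,\ \eta\in D(G),
\end{equation}
and then $q(\beta)=\|T\beta\|^2$. The operator $T$ is closed, though perhaps not densely defined, and it commutes with the unitaries of $\hat M'$ acting on $K$. The same is true of $S=XT$. Regarding the graph of $S$ as a subspace of $K\ot(L\oplus H)$, its projection $p$ lies in $\hat M\ot B(L\oplus H)$.

We now work in $L\ot K\ot K\ot H$, with legs numbered from $0$ to $3$. For $\beta\in D(T)$ and $\zeta\in K$ put $\beta'=V_{12}(\beta\ot\zeta)$ and $\Phi=(T\beta)_{13}\zeta_2$. Take $\gamma=V(\gamma'\ot\gamma'')$ and $\eta\in D(G)$, and set $a=\pi\lambda(\omega_{\gamma'',\zeta})$ and $b=\pi\lambda(\omega_{\zeta,\gamma''})$. Using $X_{23}V_{12}=V_{12}X_{13}X_{23}$, then (\ref{G}) and (\ref{T}), we get
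\begin{align*}
(\Xi_{03}\gamma_{12},X_{23}(\beta'\ot G\eta))&=(\gamma',c_\beta aG\eta)=(\gamma'\ot b\eta,T\beta)\\
&=(\gamma\ot\eta,V_{12}X_{23}^*\Phi).
\end{align*}
By linearity and continuity, the outer terms agree for all $\gamma\in K\ot K$. Let $1\ot T$ denote $T$ acting on legs $0,2$, with leg $1$ as multiplicity. We have shown that $(1\ot T)\beta'=V_{12}X_{23}^*\Phi$. Hence
$$(1\ot S)\beta'=X_{23}V_{12}X_{23}^*\Phi=V_{12}X_{13}\Phi=V_{12}\big((S\beta)_{13}\zeta_2\big).$$
This says that $p$ satisfies the hypothesis of Lemma 2.3b). So $S$ is the amplification of a closed operator from $L$ to $H$, and $q=m\ot1$ for a form $m$ on $L$.

It remains to identify $m$. For $L={\mathbb C}$ we have found that
$$(\id\ot\chi)(X^*(1\ot\xi\xi^*)X)=n(\xi)1,$$
where $n$ is a lower semicontinuous quadratic form on $H$. For general $L$, evaluation on elementary tensors gives $m(l)=n((l^*\ot1)\Xi)$. So it suffices to prove that $n(\xi)=\chi(\xi\xi^*)$.

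For $\xi\in D(F)$ this follows from (\ref{man}) and (\ref{T}). Suppose now that $n(\xi)<\infty$. By Proposition 2.2a), $n(Q^{it}\xi)=n(\xi)$. The Gaussian averages $\xi_r$ of $t\mapsto Q^{it}\xi$ lie in $D(F)$ and converge to $\xi$. Convexity and lower semicontinuity give $\|F\xi_r\|^2=n(\xi_r)\leq n(\xi)$. As $F$ is closed, $\xi\in D(F)$.\smallskip

The maps we are about to construct naturally take their values in the von Neumann algebra
$$N:=\{x\in B(K):\Delta(x)\in M\ot M\}\supset M .$$
We shall not need to know whether $N=M$.

\stat{3.2 Lemma}{$\Delta(N)=\{z\in M\ot M:(\Delta\ot\id)z=(\id\ot\Delta)z\}$. Hence $R$ extends to an involutive $^*$--antiautomorphism of $N$ with $\Delta R=(R\ot R)\Delta^{\rm op}$.}

\pf Put $y=V^*zV$. By the pentagon equation, the condition on $z$ says that $y_{13}=V_{23}y_{12}V_{23}^*$. This holds if $y\in B(K)\ot1$. Conversely, it implies $y\in B(K)\ot1$, by Lemma 2.3a) applied to the slices $(\omega\ot\id)y$. The set of such $z$ is stable under $\Ad\vartheta\circ(R\ot R)$, which gives the extension.\smallskip

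Write $\Delta_\pi=(\id\ot\pi)\Delta$, so that $\Delta_\pi(x)=X(x\ot1)X^*$. This embeds $N$ in $N\ot B(H)$. For positive $Y\in N\ot B(H)$ define
$$\Theta(Y):=(\id\ot\chi)(X^*YX).$$

\stat{3.3 Proposition}{\begin{description}
\item{\rm a)} $\Theta(x\ot\xi\xi^*)=(\id\ot\omega_{F\xi})\Delta_\pi(x)$ for $x\in N_+$ and $\xi\in D(F)$.
\item{\rm b)} $\Delta\circ\Theta=(\id\ot\Theta)\circ(\Delta\ot\id)$.
\item{\rm c)} $\Theta$ takes values in the extended positive part of $N$, and $\Delta_\pi\circ\Theta$ is an nsf operator valued weight from $N\ot B(H)$ to $\Delta_\pi(N)$.
\end{description}
Parts {\rm b)} and {\rm c)} remain true after tensoring with the identity of $B(L)$.}

\pf a) Write $x=y^*y$ and let $c_\beta$ be as above, with $L={\mathbb C}$ and $\Xi=\xi$. The value of the left hand side at $\beta$ is $\sum_j\|Fc_\beta^*y^*e_j\|^2$. By (\ref{man}) this equals $\|(y\ot1)X^*(\beta\ot F\xi)\|^2$, which is the value of the right hand side.

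b) On $K\ot K\ot H$ we have $X_{13}X_{23}V_{12}^*=V_{12}^*X_{23}$. Apply Proposition 3.1 to $X^*YX$:
\begin{align*}
V(\Theta(Y)\ot1)V^*&=V\,(\id\ot\id\ot\chi)(X_{23}^*X_{13}^*Y_{13}X_{13}X_{23})\,V^*\\
&=(\id\ot\id\ot\chi)(X_{23}^*V_{12}Y_{13}V_{12}^*X_{23}).
\end{align*}

c) The last expression is affiliated with $M\ot B(K)$. So, with $x=(1+\Theta(Y))^{-1}$, the operator $\Delta(x)$ lies in $M\ot B(K)$ as well as in $B(K)\ot M$. Thus $x\in N$. Clearly $\Theta$ is normal and faithful, and
\begin{equation}\label{bim}
\Theta(\Delta_\pi(y)^*Y\Delta_\pi(y))=y^*\Theta(Y)y,\qquad y\in N.
\end{equation}
It is semifinite because $\Theta(1\ot\xi\xi^*)$ is bounded for $\xi\in D(F)$.

An additional leg $L$ plays no part in these arguments.\smallskip

We obtain the left handed version by reflection. Let ${\cal J}:B(H)\ot N\to N\ot B(H)$ be the anti-isomorphism $k\ot x\mapsto R(x)\ot Ik^*I$, and put
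$$\Theta':=R\circ\Theta\circ{\cal J},\qquad\chi':=\Tr(Q\,\cdot).$$
If $N$ is represented on $\bar K$ by $x\mapsto R(x)^\top$, then $\Theta'$ is conjugation by a unitary followed by $\chi'\ot\id$. So it is a map of the same kind as $\Theta$. By Lemma 3.2 and Proposition 3.3, $(\pi\ot\id)\Delta\circ\Theta'$ is an nsf operator valued weight, and $\Delta\circ\Theta'=(\Theta'\ot\id)\circ(\id\ot\Delta)$. Both facts again hold with an additional leg.

\stat{3.4 Lemma}{On $B(H)\ot N\ot B(H)$ we have $\Theta'\circ(\id\ot\Theta)=\Theta\circ(\Theta'\ot\id)$.}

\pf Compose each side with the injective map $\Delta$, and use Proposition 3.3b) and its reflection. Each side becomes $\id\ot\Delta\ot\id$, followed by $\Theta'$ on the first two legs and $\Theta$ on the last two, in one order or the other. These two maps commute.

\section{Cocycles and Haar Weights}

We use the following facts on nsf weights. As usual, ${\mathfrak n}_\theta=\{x:\theta(x^*x)<\infty\}$ and ${\mathfrak m}_\theta={\rm span}\,{\mathfrak n}_\theta^*{\mathfrak n}_\theta$.
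\begin{description}
\item{(W1)} If $T$ is an nsf operator valued weight, then $\sigma^{\psi\circ T}$ extends $\sigma^\psi$, and $[D(\psi\circ T):D(\psi'\circ T)]_t=[D\psi:D\psi']_t$ \cite[Thm.~4.7]{H}.
\item{(W2)} Let $\alpha$ be a continuous one-parameter automorphism group of a von Neumann subalgebra of the algebra carrying $\theta$. Suppose that ${\mathfrak n}_\theta m\subset{\mathfrak n}_\theta$ and $\theta(mY)=\theta(Y\alpha_{-i}(m))$ for all $\alpha$--entire $m$ and all $Y\in{\mathfrak m}_\theta$. Then $\sigma^\theta$ extends $\alpha$ \cite[Thm.~3.2, Lemma 4.4]{H}.
\item{(W3)} Every strongly continuous unitary $\sigma^\psi$--cocycle equals $[D\varphi:D\psi]$ for a unique nsf weight $\varphi$ \cite{C}.
\item{(W4)} Every nsf weight is a sum of normal positive functionals. If $\psi=\sum\psi_j$ and $\chi=\sum\chi_k$ are such decompositions, then $\psi\ot\chi=\sum\psi_j\ot\chi_k$ \cite[\S\S5, 8]{St}.
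\end{description}
By (W4), $(\psi\ot\chi)\circ(\Theta\ot\id)=\psi\Theta\ot\chi$, and similarly for the other positions of the legs. We fix an arbitrary nsf weight $\psi$ on $N$, with modular group $\sigma$ and modular operator $\nabla$.

\stat{4.1 Lemma}{There are unitaries $w_t\in N\ot M$ such that, for every covariant triple,
$$[D(\psi\Theta):D(\psi\ot\chi)]_t=(\id\ot\pi)w_t.$$
For a covariant triple with $\pi$ faithful, there are unitaries $u_t\in M\ot N$ with $[D(\psi\Theta'):D(\chi'\ot\psi)]_t=(\pi\ot\id)u_t$.}

\pf Write $\psi$ as a sum of restrictions of normal positive functionals $\psi_j$ on $B(K)$. Then $\psi\Theta=\sum_j\chi\circ\Phi_j$, where $\Phi_j(Y)=(\psi_j\ot\id)(X^*YX)$. Each $\Phi_j$ is a bimodule map over $\pi(M)'$, and $\pi(M)'$ is invariant under $\alpha_t=\Ad Q^{-it}=\sigma^\chi_t$.

For $\alpha$--entire $m\in\pi(M)'$ there is a constant $C$ with $\chi(m^*km)\leq C\chi(k)$ for $k\geq0$. Moreover, $\chi(mk)=\chi(k\alpha_{-i}(m))$ for $k\in{\mathfrak m}_\chi$. Summing over $j$, we see that $\psi\Theta$ satisfies the hypotheses of (W2) on $1\ot\pi(M)'$. So the modular groups of $\psi\Theta$ and $\psi\ot\chi$ agree there, and the cocycle lies in $N\ot\pi(M)$.

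Define $w_t$ from one faithful triple, and form its direct sum with any other triple. The projections onto the two summands are in the centralizer of both weights. So the cocycle of the sum is the sum of the cocycles. As it lies in $N\ot(\pi\oplus\pi')(M)$, its second component is $(\id\ot\pi')w_t$.

Finally, ${\cal J}$ maps $\pi(M)'\ot1$ onto $1\ot\pi(M)'$. Applying the first part to $\psi R$, we see that the modular groups of $\psi\Theta'$ and $\chi'\ot\psi$ agree on $\pi(M)'\ot1$. This gives $u_t$.\smallskip

From now on the triple is faithful, and we omit $\pi$. The cocycle identity, (W1) and $\sigma_t^\chi|_M=\tau_{-t}$ give
\begin{equation}\label{mod}
w_{s+t}=w_s\,(\sigma_s\ot\tau_{-s})(w_t),\qquad \Delta\sigma_t=\Ad w_t\circ(\sigma_t\ot\tau_{-t})\circ\Delta .
\end{equation}

\stat{4.2 Lemma}{For each $t$, writing $u=u_t$ and $w=w_t$, we have
\begin{description}
\item{\rm a)} $(\id\ot\Delta)(w)=(\Delta\ot\id)(w)\,w_{12}$;
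\item{\rm b)} $(\id\ot\Delta)(u)\,w_{23}=(\Delta\ot\id)(w)\,u_{12}$.
\end{description}}

\pf a) For the covariant triple on $H\ot H$, the role of $X$ is played by $X_{12}X_{13}$ and that of $\chi$ by $\chi\ot\chi$. Hence the role of $\Theta$ is played by $\Theta\circ(\Theta\ot\id)$. By Lemma 4.1, $(\id\ot\Delta)w$ is the cocycle of $\psi\Theta\circ(\Theta\ot\id)$ with respect to $\psi\ot\chi\ot\chi$. Now pass through the intermediate weight $(\psi\ot\chi)\circ(\Theta\ot\id)=\psi\Theta\ot\chi$. By (W1) and the chain rule, the same cocycle equals $(\Delta\ot\id)(w)w_{12}$.

b) By Lemma 3.4, $\psi\Theta'\circ(\id\ot\Theta)=\psi\Theta\circ(\Theta'\ot\id)$. We compute the cocycle of this weight with respect to $\chi'\ot\psi\ot\chi$ in two ways. Passing through $\chi'\ot\psi\Theta$ gives the left hand side of b). Passing through $\psi\Theta'\ot\chi$ gives the right hand side.\smallskip

We can now prove the result on which the duality rests. Here $V$ is once more an arbitrary multiplicative unitary.

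\stat{4.3 Theorem}{$V$ is a multiplicative unitary of a locally compact quantum group $\G$ if and only if it is closable. In that case ${\cal R}(V)$ is the category $\Rep(\G)$ of unitary representations of $\G$, and $V$ and the right regular representation of $\G$ have unitarily equivalent multiples.}

\pf Suppose that $V$ is closable. Put $d_t=u_t^*w_t\in N\ot N$. By Lemma 4.2,
$$(\id\ot\Delta)(d_t)=(\id\ot\Delta)(u_t^*)\,(\Delta\ot\id)(w_t)\,(w_t)_{12}=(w_t)_{23}(d_t)_{12}.$$
So every slice $(\omega\ot\id)d_t$ belongs to the linear space
$${\cal V}_t:=\{v\in N:\Delta(v)=w_t(v\ot1)\}.$$
As $d_t$ is unitary, ${\cal V}_t\neq0$.

An element $x\in N$ with $\Delta(x)=x\ot1$ lies in $M$, so it is a scalar by Lemma 2.3a). For $v,v'\in{\cal V}_t$, this applies to $v^*v'$. By (\ref{mod}) it also applies to $\sigma_{-t}(vv^*)$. Hence ${\cal V}_t={\mathbb C}v_t$ for a unitary $v_t$.

By (\ref{mod}) again, $\sigma_s(v_t)v_s\in{\cal V}_{s+t}$. So $t\mapsto v_t^*\nabla^{it}$ is a projective representation of ${\mathbb R}$. It is continuous: if $\omega$ is a normal state, then $(\omega\ot\id)d_t$ is a strongly continuous multiple of $v_t$ and equals $1$ at $t=0$. A continuous projective unitary representation of ${\mathbb R}$ lifts to a strongly continuous one-parameter group \cite{B}. So we may choose the phases to make $t\mapsto v_t^*$ a continuous $\sigma$--cocycle.

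By (W3) there is an nsf weight $\varphi$ on $N$ with $[D\varphi:D\psi]_t=v_t^*$. Then
$$[D(\varphi\Theta):D(\varphi\ot\chi)]_t=\Delta(v_t^*)\,w_t\,(v_t\ot1)=1,$$
so $\varphi\Theta=\varphi\ot\chi$. Let $x\in N_+$ have finite weight. Evaluating on $x\ot\xi\xi^*$ and using Proposition 3.3a), we get
$$\varphi((\id\ot\omega_\eta)\Delta(x))=\|\eta\|^2\varphi(x)$$
for $\eta$ in the range of $F$, which is dense. The left hand side is a lower semicontinuous quadratic form in $\eta$. It is therefore bounded, and the identity holds for all $\eta\in H$. Every normal positive functional on $M$ is a sum of functionals $\omega_\eta$, so $\varphi$ is right invariant.

The restriction of $\varphi$ to $M$ is semifinite. Indeed, let $e\in M$ be the supremum of the supports of the positive elements of $M$ of finite weight. For $x$ as above and $\omega\geq0$, the element $(\id\ot\omega)\Delta(x)$ is one of them. So $((1-e)\ot1)\Delta(x)=0$. Such $x$ span a $\sigma$--weakly dense subspace of $N$, whence $e=1$. Thus $\varphi|_M$ is a right Haar weight and, by Proposition 2.2b), $\varphi|_M\circ R$ is a left Haar weight.

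Now suppose only that $V$ is a multiplicative unitary of some $\G$. A representation $U$ of $V$ satisfies $U_{13}=U_{12}^*V_{23}U_{12}V_{23}^*$, so its second leg is in $M$. Its defining equation then reads $(\id\ot\Delta)U=U_{12}U_{13}$. Hence ${\cal R}(V)=\Rep(\G)$.

From \cite{KV1,KV2} we use two facts. First, $\G$ has a unitary antipode $R_\G$, which reverses the coproduct. Secondly, the right regular representation $V_\G$ is a multiplicative unitary of $\G$, and its antipodes are restrictions of $\sigma$--strong$^*$ closed operators, so $V_\G$ is closable.

Let $W$ be either $V$ or $V_\G$. For $U\in\Rep(\G)$ we have $U_{13}W_{23}=U_{12}^*W_{23}U_{12}$, so $U\times W$ is a multiple of $W$. The conjugation $\bar U=(\top\ot R_\G)U$ preserves $\Rep(\G)$ and reverses tensor products. Hence $\bar V\times W$ is a multiple of $W$ and, being conjugate to $\bar W\times V$, also a multiple of $\bar V$. It follows that $V$ and $V_\G$ have equivalent multiples. So there are normal isomorphisms between the von Neumann algebras generated by their legs that carry $V$ to $V_\G$. Closability is preserved by such isomorphisms, so $V$ is closable.\smallskip

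Recall from \cite{SW} that a multiplicative unitary $V$ on a separable space is {\it modular} if there are non-singular positive self-adjoint operators $P$, $\hat P$ on $K$ and a unitary $\tilde V$ on $\bar K\ot K$ such that $V$ commutes with $\hat P\ot P$ and
$$(\alpha\ot\xi,V\beta\ot\eta)=(\bar\beta\ot P\xi,\tilde V\,\bar\alpha\ot P^{-1}\eta)$$
for $\alpha,\beta\in K$, $\xi\in D(P)$ and $\eta\in D(P^{-1})$. It is {\it manageable} if one can take $\hat P=P$.

\stat{4.4 Corollary}{Every modular multiplicative unitary, in particular every manageable one, is a multiplicative unitary of a locally compact quantum group.}

\pf By \cite[Thm.~2.3]{SW}, the first antipode is a restriction of the product of a normal antiautomorphism and an analytic generator of the group $\Ad P^{2it}$. It is therefore closable. The dual $\vartheta V^*\vartheta$ is modular too \cite[Prop.~2.2]{SW}, so the second antipode is closable.

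\section{Duality for Locally Compact Quantum Groups}

Let ${\cal T}_\rho$ be a strict tensor $C^*$--category whose objects are the powers of $\rho$. Let $K\subset(\rho,\rho^2)$ be a non-zero Hilbert space of arrows, so that $\phi^*\circ\psi=(\phi,\psi)1_\rho$ for $\phi,\psi\in K$. Put $K^0={\mathbb C}1_\rho$ and $K^n=K^{n-1}\times1_\rho\circ K$, closed linear spans being understood. We consider the following conditions.
\begin{description}
\item{\rm a)} $K\times1_{\rho^m}$ has zero left annihilator for every $m\geq0$.
\item{\rm b)} $K$ is {\it ambidextrous}: $K^2=1_\rho\times K\circ K$.
\item{\rm c)} If $T\in(\rho^m,\rho^n)$, then $T\times1_\rho\circ K^m\subset K^n$, and $T\times1_\rho=0$ only if $T=0$.
\end{description}
Assume a) and b), and identify $\psi\ot\psi'$ with $\psi\times1_\rho\circ\psi'$. By \cite[Lemma 4.11, Thm.~4.12]{DPR}, we have $K^n=1_{\rho^{n-1}}\times K\circ K^{n-1}$, and
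\begin{equation}\label{V}
V(\psi\times1_\rho\circ\psi')=1_\rho\times\psi'\circ\psi
\end{equation}
defines a multiplicative unitary.

Conversely, let $W$ be a multiplicative unitary on $K_W\ot K_W$. The operators $W^*(\psi\ot\cdot)$, $\psi\in K_W$, form an ambidextrous Hilbert space $H_W\subset(W,W\times W)$ in ${\cal R}(W)$, and its multiplicative unitary is equivalent to $W$ \cite[Prop.~4.3]{DPR}. The {\it minimal category} ${\cal S}_W$ is the tensor $C^*$--subcategory generated by $H_W$.

Theorem 6.13 of \cite{DPR} states that, if a) and b) hold and $K$ generates ${\cal T}_\rho$, then $({\cal T}_\rho,K)$ is isomorphic to $({\cal S}_V,H_V)$. In that case c) holds as well, since $H_V^m$ consists of the operators $(V^{\times m})^*(\phi\ot\cdot)$ with $\phi\in K^{\ot m}$. The embedding itself needs only a)--c). This is essentially the argument of \cite{PR}, which we include for completeness.

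\stat{5.1 Lemma}{Under {\rm a)--c)} there is a faithful tensor $^*$--functor $\Phi:{\cal T}_\rho\to{\cal R}(V)$ with $\Phi(\rho)=V$ and $\Phi(\psi)=V^*(\psi\ot\cdot)$ for $\psi\in K$.}

\pf Define unitaries $j_n:K^{\ot n}\to K^n$ by $j_0(1)=1_\rho$, $j_1=\id$ and
$$j_{m+n}(\phi\ot\phi')=1_{\rho^m}\times j_n(\phi')\circ j_m(\phi).$$
For $T\in(\rho^m,\rho^n)$ define $\Phi(T)$ by $j_n(\Phi(T)\phi)=T\times1_\rho\circ j_m(\phi)$. By a) and c), $\Phi$ is a faithful $^*$--functor into Hilbert spaces. The interchange law gives $\Phi(T\times1_\rho)=\Phi(T)\ot1$ and $\Phi(1_\rho\times T)=1\ot\Phi(T)$. From (\ref{V}), by induction on $m$,
$$j_m(\phi)\times1_\rho\circ\psi=j_{m+1}\big((V^{\times m})^*(\phi\ot\psi)\big).$$
For $m=1$ this is the formula for $\Phi$ on $K$. Composing on the left with $T\times1_{\rho^2}$ shows that $\Phi(T)$ intertwines $V^{\times m}$ and $V^{\times n}$.\smallskip

We can express closability in terms of arrows. A normal functional on $B(K)$ has the form $\omega=\sum_n\omega_{\phi_n,\psi_n}$ with $\sum_n\|\phi_n\|\|\psi_n\|<\infty$. It defines two operators on $K$:
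\begin{equation}\label{ops}
\psi\mapsto\sum_n\phi_n^*\times1_\rho\circ1_\rho\times\psi\circ\psi_n,\qquad
\psi\mapsto\sum_n1_\rho\times\psi_n^*\circ\psi\times1_\rho\circ\phi_n .
\end{equation}
We call $K$ {\it closable} if, for each of the two formulas, the $\omega$ giving self-adjoint operators separate the points of $B(K)$.

\stat{5.2 Theorem}{Let $({\cal T}_\rho,K)$ satisfy {\rm a)--c)}. The following are equivalent.
\begin{description}
\item{\rm i)} $K$ is closable.
\item{\rm ii)} There are a locally compact quantum group $\G$, a multiplicative unitary $W$ of $\G$, and a faithful tensor $^*$--functor ${\cal T}_\rho\to\Rep(\G)$ taking $\rho$ to $W$ and $K$ onto $H_W$.
\end{description}
The quantum group $\G$ is then unique up to isomorphism, and $W$ is its regular representation up to multiplicity. Every locally compact quantum group occurs.

In particular, if {\rm a)} and {\rm b)} hold and $K$ generates ${\cal T}_\rho$, then $({\cal T}_\rho,K)$ is isomorphic to a minimal category $({\cal S}_W,H_W)$ of a locally compact quantum group if and only if $K$ is closable.}

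\pf By (\ref{V}), the operators in (\ref{ops}) are $\lambda(\omega)$ and $\hat\lambda(\omega)^*$. So, by Lemma 2.1, $K$ is closable if and only if $V$ is. Thus i) implies ii), with $W=V$, by Theorem 4.3 and Lemma 5.1.

A functor as in ii) preserves the relation (\ref{V}), so $V$ is equivalent to $W$. This determines $\G$, and it gives i) by Theorem 4.3. That theorem also identifies $W$ up to multiplicity. A given $\G$ arises from ${\cal S}_{V_\G}$. Finally, if $K$ generates ${\cal T}_\rho$, then c) holds and the image of the functor is ${\cal S}_W$.\smallskip

The algebraic duality theorem can be sharpened in the same way. Let $\sigma$ be a unital endomorphism of a unital $C^*$--algebra ${\cal A}$, and let $K\subset{\cal A}$ be a Hilbert space with zero left annihilator. Suppose that
\begin{description}
\item{\rm a$'$)} ${\cal A}$ is the smallest $\sigma$--stable $C^*$--subalgebra containing $K$;
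\item{\rm b$'$)} $\psi\sigma(x)=\sigma^2(x)\psi$ for $\psi\in K$ and $x\in{\cal A}$;
\item{\rm c$'$)} $\sigma(K)K\subset K^2$;
\item{\rm d$'$)} $(\sigma,\sigma)K=K$ in the tensor $C^*$--category of intertwiners generated by $K$.
\end{description}
By \cite[Thm.~6.12]{DPR}, ${\cal A}$ is simple and $({\cal A},\sigma,K)$ is isomorphic to the model $({\cal A}_V,\sigma_V,H_V)$, which is the Doplicher--Roberts algebra of ${\cal S}_V$ with its canonical endomorphism. The multiplicative unitary $V$ is unique up to equivalence and is given by $V\psi\psi'=\sigma(\psi')\psi$. The operators (\ref{ops}) become $\psi\mapsto\sum_n\phi_n^*\sigma(\psi)\psi_n$ and $\psi\mapsto\sum_n\sigma(\psi_n)^*\psi\phi_n$. Lemma 2.1 and Theorem 4.3 now give the following.

\stat{5.3 Theorem}{A system $({\cal A},\sigma,K)$ satisfying {\rm a$'$)--d$'$)} is isomorphic to the model of a multiplicative unitary of a locally compact quantum group if and only if $K$ is closable. The quantum group is unique up to isomorphism.}

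\noindent{\bf Remark.} Theorem 6.11 of \cite{DPR} uses the regularity condition $K^*\sigma(K)=KK^*$. We do not know whether this condition implies closability. By Theorem 4.3, that is the same as asking whether every regular multiplicative unitary has Haar weights. Nor do we know whether the closability of one antipode implies that of the other.

\section{Appendix. A Non-Closable Multiplicative Unitary}

We use a solution of the pentagon equation due to Kashaev and Sergeev \cite{KS}. On $(0,1)^2$ put
$$v(x,y)=(xy,\,x*y),\qquad x*y=\frac{(1-x)y}{1-xy}.$$
This is a diffeomorphism, with inverse $(a,b)\mapsto(a/y,y)$, where $y=a+b-ab$. Using $1-x*y=(1-y)/(1-xy)$, one checks that
$$(x*y)\big((xy)*z\big)=x*(yz),\qquad(x*y)*\big((xy)*z\big)=y*z.$$
These identities say that $v_{23}v_{13}v_{12}=v_{12}v_{23}$. Hence $Vf=|\det v'|^{1/2}f\circ v$ is a multiplicative unitary for $K=L^2(0,1)$.

Let $E=L^2(\frac12,1)$. Then $V(E\ot K)$ consists of the functions supported where $xy>\frac12$, so it is a proper subspace of $E\ot K$. Thus $E$ is invariant under $\hat M$ but does not reduce it. So $\hat M$ is not self-adjoint, and $V$ is not closable. The pair $({\cal S}_V,H_V)$ satisfies all the hypotheses of \cite[Thm.~6.13]{DPR}, yet by Theorem 5.2 it is not a minimal category of any locally compact quantum group.

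\end{document}
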